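\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\arccosh}{\operatorname{arccosh}}
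\newcommand{\nn}[1]{{|\!|\!|#1|\!|\!|}}

\title[Collapse of the Lyapunov exponent on a Cantor set]{Collapse of the Lyapunov Exponent on a Cantor Set of Energies for Quasiperiodic Schr\"odinger Operators with Gevrey Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a fixed Gevrey potential, the Lyapunov exponent can drop from almost its largest possible value to exactly zero at uncountably many energies. Let $\alpha\in\R^d$ be any rationally independent frequency, let $\lambda>0$ be any coupling, and let $\varepsilon>0$. We construct a potential $v$ with $\|v\|_{C^0}\le1$, lying in $G^{\mathfrak s}(\T^d,\R)$ for every $\mathfrak s>1+1/d$, and a Cantor set $\mathcal C$ such that each $E\in\mathcal C$ is the limit of energies $E_j\downarrow E$ with
\[
L_v(E)\ge\arccosh(1+\lambda)-\varepsilon,\qquad L_v(E_j)=0 .
\]
The exponent never exceeds $\arccosh(1+\lambda)$ on the spectrum, so the size of the jump is optimal. For Diophantine $\alpha$, the set $\mathcal C$ lies in the absolutely continuous spectrum. This strengthens a theorem of Xu and Zhang, which gives a partial drop at one energy, for one Diophantine frequency and large coupling.
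\end{abstract}

\maketitle

\section{Introduction and main result}

Let $d\ge1$ and $\T^d=\R^d/\Z^d$. Let $\alpha\in\R^d$ be \emph{rationally independent}, meaning that $1,\alpha_1,\dots,\alpha_d$ are linearly independent over $\mathbb Q$. A continuous function $v\colon\T^d\to\R$ and a coupling $\lambda>0$ define the operators
\[
(H_{\alpha,\lambda v,x}u)_m=u_{m+1}+u_{m-1}+\lambda v(x+m\alpha)u_m,\qquad x\in\T^d,
\]
on $\ell^2(\Z)$, with a common spectrum $\Sigma$. Their transfer matrices and Lyapunov exponent are
\begin{equation}\label{eqLE}
\begin{gathered}
A_{v,E}(x)=\begin{pmatrix}E-\lambda v(x)&-1\\1&0\end{pmatrix},\\
L_v(E)=\inf_{m\ge1}\frac1m\int_{\T^d}\log\|A_{v,E}(x+(m-1)\alpha)\cdots A_{v,E}(x)\|\,dx .
\end{gathered}
\end{equation}
The function $L_v$ is nonnegative and upper semicontinuous. Outside $\Sigma$ it is positive and continuous. We refer to \cite{DF} for the general theory.

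\begin{definition}
For $\mathfrak s>1$, the Gevrey class $G^{\mathfrak s}(\T^d,\R)$ consists of the smooth functions $v$ for which there is $K$ with $\|\partial^\beta v\|_{C^0}\le K^{|\beta|+1}(|\beta|!)^{\mathfrak s}$ for all multi-indices $\beta$.
\end{definition}

Xu and Zhang \cite{XZ} proved that $L_v$ can be discontinuous for a fixed Gevrey potential. They take $d=1$, a Diophantine frequency of exponent $\tau\ge1$, an index $\mathfrak s>1+\tau$ and a large coupling. They obtain $v\in G^{\mathfrak s}$ and $E_j\downarrow0$ with $L_v(0)\ge(1-o(1))\log\lambda$ and $L_v(E_j)\le(1-c_*)\log\lambda$, where $c_*=1/8192$.

We ask how large such a jump can be, and at how many energies it can occur. If $\|v\|_{C^0}\le1$, an elementary comparison (Lemma~\ref{lemUpper}) gives
\begin{equation}\label{eqApriori}
0\le L_v(E)\le\arccosh(1+\lambda),\qquad E\in\Sigma .
\end{equation}
Our main theorem shows that the exponent can jump across essentially this whole range, at every point of a Cantor set.

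\begin{theorem}\label{thmMain}
Let $d\ge1$, let $\alpha\in\R^d$ be rationally independent, and let $\lambda>0$ and $\varepsilon>0$. There exist a potential
\[
v\in\bigcap_{\mathfrak s>1+1/d}G^{\mathfrak s}(\T^d,\R),\qquad\|v\|_{C^0}\le1,
\]
and a Cantor set $\mathcal C\subset\Sigma$ with the following property. For every $E\in\mathcal C$ there is a sequence $E_j\downarrow E$ such that
\[
L_v(E)\ge\arccosh(1+\lambda)-\varepsilon,\qquad L_v(E_j)=0\quad\text{for all }j .
\]
\end{theorem}

Since $\arccosh(1+\lambda)>\log\lambda$, adding a constant to $v$ yields the conclusion of \cite{XZ} with the best constant $c_*=1$. For $d=1$ it does so for every irrational frequency and for all $\mathfrak s>2$ at once. In particular, the set $\{E:L_v(E)=0\}$ need not be closed.

For Diophantine frequencies, the discontinuities persist even if a null set of energies is ignored. Here $\alpha$ is \emph{Diophantine} if $\inf_{\bk\in\Z^d\setminus\{0\}}|\bk|^\tau\|\bk\cdot\alpha\|_\T>0$ for some $\tau$.

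\begin{corollary}\label{corAC}
If $\alpha$ is Diophantine, the potential of Theorem~\ref{thmMain} can be chosen so that $\{E:L_v(E)=0\}$ has positive Lebesgue measure in every neighborhood of every point of $\mathcal C$. Hence $\mathcal C$ is contained in the almost sure absolutely continuous spectrum.
\end{corollary}

\subsection*{Context and related results}

For analytic $v$ the exponent is continuous in $E$ at every rationally independent frequency. This is due to Bourgain--Jitomirskaya \cite{BJ} for $d=1$ and to Bourgain \cite{Bo} in general. For $d=1$ and $1<\mathfrak s<2$, continuity is known for Diophantine frequencies by Klein \cite{Kl} and Cheng--Ge--You--Zhou \cite{CGYZ}, and for a subexponential Brjuno class by Wang \cite{XW}. At these frequencies, therefore, the range $\mathfrak s>2$ of Theorem~\ref{thmMain} cannot be enlarged except possibly by its endpoint. For $d\ge2$, Powell \cite{Po} proved continuity for Diophantine frequencies when $\mathfrak s$ is close to $1$.

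The first smooth examples of discontinuity are due to Wang--You \cite{WY13}, who later made the exponent drop to zero \cite{WY18}. Gevrey examples were given by Ge--Wang--You--Zhao \cite{GWYZ} and Liang--Tao--You \cite{LTY}. All of these vary the cocycle or the potential and impose an arithmetic condition. Damanik--Gan--Kr\"uger \cite{DGK} found large sets of energy discontinuities for limit-periodic potentials. The closest earlier result is that of \cite{XZ}.

We do not treat the endpoint $\mathfrak s=1+1/d$, and we make no claim of optimal regularity for $d\ge2$. The potential depends on $\alpha$ and $\lambda$, and our set $\mathcal C$ has Hausdorff dimension zero.

\subsection*{Strategy of the proof}

The mechanism behind the drop is a resonance that is exact on a whole set of phases, as in \cite{WY13,WY18}. From \cite{XZ} we take the ideas of imposing such resonances at a sequence of energies and of interpolating logarithmically between quantities of very different size. We work with Green functions instead of singular directions. The proof has three parts.

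\smallskip
\noindent\textbf{1. Wells with a prescribed zero mode.}
Dirichlet's theorem provides $\bk_n$ with $\bk_n\cdot\alpha\equiv1/Q_n$ very small. Every orbit then crosses a level set of $\bk_n\cdot x$ once in each period of length $Q_n$. At each crossing we prescribe a decaying solution and read off a potential well from the equation. Obtaining the potential from a solution is a classical device, used for zero exponents by Bjerkl\"ov \cite{Bj}. The wells at all crossings have the same eigenvalue, so together they form a very narrow band. Only Dirichlet's theorem is used, so no arithmetic condition arises.

\smallskip
\noindent\textbf{2. A tree of energies.}
Inside each band we dig three new families of wells, with slightly different eigenvalues. Each family is then lifted off resonance by a tiny amount $M_n$. Resolvent gluing in the style of Fr\"ohlich--Spencer \cite{FS} shows that the Green function retains almost all of its decay rate. Two of the three families are subdivided again, and the infinite branches give $\mathcal C$.

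\smallskip
\noindent\textbf{3. Exact cancellation.}
In the third family we remove the lift exactly, which creates a bounded solution for every phase. Later wells disturb this cancellation, so all the cancellations are arranged together by a fixed point argument. This resembles the counterterms of P\"oschel \cite{Pos}.

\section{Gevrey calculus for germs and Green functions}

In Sections 2--6 we fix $\gamma>0$ and study
\[
(\cH_V(x)u)(k)=-u(k+1)-u(k-1)+V(x+k\alpha)u(k).
\]
The map $u(k)\mapsto(-1)^ku(k)$ conjugates $\cH_V(x)$ to $H_{\alpha,V,x}$.

\begin{remark}[Convention on constants]
The letters $C,c$ denote positive constants depending only on $d$ and $\gamma$. The construction has one parameter $\delta>0$, which is taken sufficiently small in terms of $d$ and $\gamma$. All estimates are uniform in the phase and in the level of the induction.
\end{remark}

\subsection{A scale of Banach algebras}

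Put $\omega_j=j^{1/d}\exp((\log j)^{2/3})$ for $j\ge1$. For $0<t\le1$ and the germ $f$ of a smooth function at a phase $x$, define
\[
\|f\|_t=\sum_\beta\frac{|\partial^\beta f(x)|}{\beta!\,\mu_{|\beta|}(t)},\qquad
\mu_p(t)=\prod_{j=1}^p\max\{t^{-1},\omega_j\},\qquad
[f]_t=\|f\|_t-|f(x)| .
\]
We call $[f]_t$ the \emph{oscillation} of $f$. For a function on $\T^d$, a bound on $\|\cdot\|_t$ is understood to hold at every phase. If $f(x)\ne0$, then $|f|=\pm f$ is again a smooth germ.

\begin{lemma}\label{lemCalc}
\begin{enumerate}
\item The Taylor series with finite norm form a Banach algebra, and
\[
[fg]_t\le[f]_t\|g\|_t+|f(x)|[g]_t,\qquad[e^f]_t\le e^{f(x)}\bigl(e^{[f]_t}-1\bigr).
\]
If $f(x)\neq0$ and $[f]_t\le|f(x)|/2$, then $\|1/f\|_t\le2/|f(x)|$ and $[\log|f|]_t\le2[f]_t/|f(x)|$.
\item If $t'\le t$, then $[f]_{t'}\le(t'/t)[f]_t$. Also $\|f\|_1\le t^{-J(t)}\|f\|_t$, where $J(t)=\#\{j:\omega_j<1/t\}$.
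\item If $\|V\|_1$ is bounded on $\T^d$, then $V\in G^{\mathfrak s}$ for every $\mathfrak s>1+1/d$.
\item There is a smooth $\Theta\colon\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with the following property. If $\zeta$ is affine, $t\le1/2$ and $t|\nabla\zeta|\log^2(1/t)\le c$, then $[\Theta\circ\zeta]_t\le Ct|\nabla\zeta|\log^2(1/t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\omega_j$ increases, $\mu_{p+q}\ge\mu_p\mu_q$. This gives submultiplicativity, and the rest of (1) follows by expanding in powers of $f-f(x)$. For (2), compare the products $\mu_p$ factor by factor, using $\omega_1=1$. Part (3) holds because $\omega_j\le K j^{\mathfrak s-1}$ for some $K=K(\mathfrak s)$.

For (4), the infinite convolution of \cite[Theorem~1.3.5]{Ho}, with lengths proportional to $1/(j\log^2(j+1))$, has a primitive $\Theta$ with $|\Theta^{(p)}|\le C^pp!\prod_{j\le p}\log^2(j+1)$. Treating $j\le t^{-2d}$ and $j>t^{-2d}$ separately gives $\log^2(j+1)\le Ct\log^2(1/t)\max\{t^{-1},\omega_j\}$. So the terms of order $p$ contribute at most $(Ct|\nabla\zeta|\log^2(1/t))^p$.
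\end{proof}

\subsection{Green functions}

For a matrix of germs indexed by $\Z$ and a rate $\nu\ge0$, set
\[
\nn{A}_{\nu,t}=\sum_{p\in\Z}e^{\nu|p|}\sup_k\|A(k,k+p)\|_t .
\]
This norm is submultiplicative and invariant under transposition.

Every operator $H$ that we invert is a Jacobi matrix with off-diagonal entries $-1$, whose diagonal is a smooth $\ell^\infty$-valued function of the phase near $x$. Suppose its Taylor series has a right inverse of finite norm. Then the self-adjoint operator $H(x)$ is onto, hence invertible, and that right inverse is the Taylor series of $H^{-1}$. We may therefore use Neumann series in $\nn{\cdot}_{\nu,t}$.

If $G=H^{-1}$ exists, there are \emph{Weyl solutions} $\phi_\pm$ of $H\phi=0$, decaying at $\pm\infty$ and locally smooth in the phase, with $G(k,l)=\phi_-(k)\phi_+(l)$ for $k\le l$. In particular,
\begin{equation}\label{eqFactor}
G(k,m)G(m,l)=G(m,m)G(k,l),\qquad k\le m\le l .
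\end{equation}
We write $\langle u,u'\rangle=\sum_ku(k)u'(k)$ and $(u\otimes u)(k,l)=u(k)u(l)$.

\section{Scales, passages and control sites}

\subsection{Scaling parameters}

Start with $Q_0=1$ and $\bk_0=0$. Given $Q_n$, put
\begin{gather*}
\delta_n=4^{-n}\delta,\qquad r_n=\delta_n^{-2}(1+\log Q_n),\qquad t_n=Q_n^{-1/d}r_n^{-10},\\
D_n=\delta_n^2Q_n,\qquad M_n=e^{-\delta_nQ_n},\qquad\eta_n=M_n^{2/3},\qquad\gamma_n=\gamma-31\delta+30\cdot2^{-n}\delta .
\end{gather*}
By Dirichlet's theorem and rational independence, we can choose $\bk_{n+1}\in\Z^d$ and a real number $Q_{n+1}$ with
\begin{equation}\label{eqDirichlet}
|\bk_{n+1}|_\infty\le Q_n^{1/d}r_n^2,\qquad\bk_{n+1}\cdot\alpha\equiv\frac1{Q_{n+1}}\pmod 1,\qquad Q_{n+1}\ge Q_nr_n^{2d}.
\end{equation}
No upper bound on $Q_{n+1}$ will be needed.

Once a level $n$ is fixed, we write $Q,D,M,r,t,\|\cdot\|,[\cdot]$ for the quantities at level $n$, and we use primes for level $n+1$. Likewise $\nn{\cdot}=\nn{\cdot}_{\gamma_n,t_n}$ and $\nn{\cdot}'=\nn{\cdot}_{\gamma_{n+1},t_{n+1}}$. The symbols $O(\cdot)$ and $O'(\cdot)$ refer to $\|\cdot\|$ and $\|\cdot\|'$. We put $\kappa=t'/t$.

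\begin{lemma}\label{lemScales}
For every $n\ge0$,
\[
Q\le16\delta^2D',\qquad\max\{Q',r'\}\le e^{D'},\qquad\kappa\le(r')^{-2},\qquad\kappa^d\le Q/Q' .
\]
There is $n_0\ge1$ such that $\|f\|_1\le e^{CD_n}\|f\|_{t_n}$ for all $n\ge n_0$.
\end{lemma}

\begin{proof}
By \eqref{eqDirichlet}, $Q'\ge Q\delta_n^{-4}$. Hence $D'=\delta_n^2Q'/16$ is at least $Q/(16\delta^2)$ and at least $\sqrt{Q'}/16$. This gives the first two bounds. The next two follow from $\kappa=(Q/Q')^{1/d}(r/r')^{10}$ and $(Q/Q')^{1/d}\le r^{-2}$.

Next, $\log Q_n\ge cn^2$, so $\log r_n=O(\sqrt{\log Q_n})$ as $n\to\infty$. For large $n$ it follows that $\omega_j\ge1/t_n$ whenever $j\ge Q_n/r_n^2$. Since $\log(1/t_n)\le Cr_n$, we get $J(t_n)\log(1/t_n)\le CQ_n/r_n\le CD_n$. Now apply Lemma~\ref{lemCalc}(2).
\end{proof}

For $n\ge1$ we have $e^{CD_n}=M_n^{-C\delta_n}$ and $e^{-cQ_n}=M_n^{c/\delta_n}$. So a factor $e^{CD_n}$, and in particular a power of $Q_n$, is absorbed by any fixed positive power of $M_n$. Also $e^{-cQ_n}$ is smaller than any fixed power of $M_n$. We use these facts without comment.

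\subsection{The tree and its passages}

A \emph{node of level} $n$ is a word $a=i_1\dots i_n$ with $i_1,\dots,i_{n-1}\in\{0,1\}$ and $i_n\in\{0,1,2\}$. The empty word is the \emph{root}. A node is \emph{terminal} if its last letter is $2$. Every other node $w$ has the three \emph{children} $w0,w1,w2$. The \emph{energy} of a node is
\[
E_a=\sum_{m=1}^ni_m\eta_m .
\]
Assign to the $3\cdot2^{n-1}$ nodes of level $n\ge1$ distinct, equally spaced points $y_a\in\R/\Z$, and assign $0$ to the root. A \emph{passage} of $a$ at the phase $x$ is a real number $s$ with
\[
\bk_n\cdot x+s/Q_n\equiv y_a\pmod1 .
\]
The passages of $a$ form a progression $(s_j)_{j\in\Z}$ of step $Q_n$. Each is an affine germ with gradient $-Q_n\bk_n$. Replacing $x$ by $x+\alpha$ shifts them by $-1$. The passages of the root are the integers. For $n\ge1$, the passages of all nodes of level $n$ together have spacing
\[
\Delta_n=Q_n/(3\cdot2^{n-1})\ge\delta^{-2}D_n .
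\]

We attach to each node a smooth weight $\chi_a\ge0$ on $\T^d$, and write $\chi_a(k)$ for the germ of $\chi_a(\cdot+k\alpha)$ at $x$. An integer $k$ is a \emph{control site} of $a$ if $x+k\alpha\in\supp\chi_a$. It \emph{belongs} to the nearest passage of $a$.

The root has weight $1$. Let $a$ be a child of a node $w$ of level $n$. Let $s'$ be a passage of $a$, and let $s_j$ be the passages of $w$. Put
\[
\vartheta_j=\Theta\Bigl(2-\frac{2|s_j-s'|}{D'}\Bigr),\qquad\chi_a(k)=\frac{\vartheta_j}{\sum_i\vartheta_i}\,\chi_w(k),
\]
whenever $k$ belongs to $s_j$ and $|s_j-s'|\le D'$. Set $\chi_a(k)=0$ at the sites not obtained in this way from any $s'$. The rule commutes with the shift $x\mapsto x+\alpha$, so it defines a smooth function on $\T^d$.

\begin{lemma}\label{lemWeights}
In this situation $\supp\chi_a\subset\supp\chi_w$. The control sites $k$ belonging to $s'$ satisfy $|k-s'|\le2D'$, and summing over them gives
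\[
\sum_k\chi_a(k)=1,\qquad\sum_k\|\chi_a(k)\|\le2 .
\]
Moreover, for all constants $b_0\in\R$ and $|b_1|\le2$,
\begin{equation}\label{eqCut}
\bigl[\Theta\bigl(b_0+b_1(s_j-s')/D'\bigr)\bigr]\le r^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqDirichlet}, the gradient of $(s_j-s')/D'$ is at most $CQ^{1/d}r^3$. Lemma~\ref{lemCalc}(4) then bounds the left side of \eqref{eqCut} by $Cr^{-5}$. A fixed proportion of the nonzero $\vartheta_j$ equal $1$, so $\sum_j\|\vartheta_j/\sum_i\vartheta_i\|\le1+Cr^{-4}$. The remaining claims follow by induction, since $\prod_n(1+Cr_n^{-4})\le2$ and $D'+2D\le2D'$.
\end{proof}

\section{Adapted potentials and localized perturbations}

\subsection{Adapted potentials}

Put $\epsilon_n=\sum_{1\le m<n}M_m^{1/6}$, so that $\epsilon_n\le\delta$.

\begin{definition}\label{defAdapted}
Let $a$ be a node of level $n\ge1$, and let $\cF$ be the set of control sites of all other nodes of level $n$. A smooth $V\colon\T^d\to\R$ is \emph{adapted to} $a$ if, at every phase, $H=\cH_V-E_a$ has an inverse $G$ and the following hold.
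\begin{enumerate}[label=(H\arabic*),start=0]
\item $\|V\|\le2e^\gamma+1-2^{-n}$.
\item $\nn{G}\le M^{-2}$ and $\nn{G\one_\cF}\le M^{-3/4}$.
\item For each passage $s_j$ of $a$ there are germs $\psi_j(k)$, indexed by the control sites of $s_j$, such that
\[
\bigl\||\psi_j(k)|-1\bigr\|\le\epsilon_n,\qquad\sum_k\chi_a(k)|\psi_j(k)|=1,\qquad\|MG(k,l)-\psi_j(k)\psi_j(l)\|\le M^{1/4}.
\]
\item If $m,m'$ are control sites of consecutive passages of $a$, then $G(m,m')$ does not vanish at $x$ and $[\log|G(m,m')|]\le D$.
\item Let $\rho_j=\chi_a\sgn\psi_j$ on the control sites of $s_j$, and $\rho_j=0$ elsewhere. Then $N_j=M^2\langle G\rho_j,G\rho_j\rangle$ satisfies $N_j(x)\le Q$ and $[N_j]\le N_j(x)/4$.
\end{enumerate}
By convention, the only potential adapted to the root is $V_0\equiv2\cosh\gamma$.
\end{definition}

Let $V$ be adapted to a node $w$ of level $n\ge0$. At a control site, $G(k,k)=\phi_-(k)\phi_+(k)>0$. We choose the overall sign of each $\psi_j$ to match that of $\phi_+$; the proof below shows that this is possible. Thus $\rho_j=\chi_w\sgn\phi_+$ on the control sites of $s_j$, and we use this formula for $n=0$ as well. Define
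\[
\Phi_j^\pm=\langle\rho_j,\phi_\pm\rangle>0,\qquad
\Gamma_j^+=\log\frac{\Phi_j^+}{\Phi_{j+1}^+},\qquad
\Gamma_j^-=\log\frac{\Phi_{j+1}^-}{\Phi_j^-}.
\]

\begin{lemma}\label{lemWeyl}
We have $\nn{G}\le e^{D'}$ and
\begin{equation}\label{eqGamma}
cQ\le\Gamma_j^\pm(x)\le CQ,\qquad[\Gamma_j^\pm]\le CD,\qquad\bigl\|\log|G(m,m')|\bigr\|\le CQ,
\end{equation}
where $m,m'$ are control sites that are equal or belong to consecutive passages. If $n\ge1$ and $k$ belongs to $s_j$, then
\begin{equation}\label{eqWeyl}
\begin{gathered}
\phi_\pm(k)=\Phi_j^\pm\psi_j(k)\bigl(1+O(M^{1/4})\bigr),\qquad M\Phi_j^+\Phi_j^-=1+O(M^{1/4}),\\
M(G\rho_j)(k)=\psi_j(k)+O(M^{1/4}).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$ we have $G(k,l)=e^{-\gamma|k-l|}/(2\sinh\gamma)$ and $\Gamma_j^\pm=\gamma$, and the claims are clear. Let $n\ge1$. The bound on $\nn G$ follows from (H1) and Lemma~\ref{lemScales}.

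If $k_0$ is the first control site of $s_j$, then $\phi_+(k)=G(k_0,k)/\phi_-(k_0)$. By (H2), this is a multiple of $\psi_j(k)(1+O(M^{1/4}))$, with a factor independent of $k$. Summing against $\rho_j$ identifies the factor. The last control site gives the same for $\phi_-$. The other two formulas in \eqref{eqWeyl} now follow from (H2).

For $m,m'$ in the passages $s_j,s_{j+1}$, \eqref{eqWeyl} gives $\Gamma_j^\pm=-\log(M|G(m,m')|)+O(1)$. So (H3) bounds the oscillation of $\Gamma_j^\pm$, and (H1) bounds its value from below. At the phase $x$, (H1) and (H2) give $|\phi_+(m'+1)/\phi_+(m')|=|G(m',m'+1)/G(m',m')|\le M^{-2}$. Solving backwards yields $|\phi_+(m)|\le e^{CQ}|\phi_+(m')|$, which bounds $\Gamma_j^\pm(x)$ from above. The last bound in \eqref{eqGamma} follows from these estimates and (H2).
\end{proof}

Perturbations on the control sites of other nodes have little effect.

\begin{lemma}\label{lemStable}
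Let $V$ be adapted to a node $w$ of level $n\ge1$. Let $Y$ be a diagonal operator supported on $\cF$ with $\sup_k\|Y(k)\|\le M^{0.9}$. Then $G_Y=(H+Y)^{-1}$ exists and $\nn{G_Y-G}\le2M^{-0.6}$. If $m\le m'\le m+2Q$ are control sites of $w$, then
\[
G_Y(m,m')=G(m,m')e^{\Xi},\qquad\|\Xi\|\le1 .
\]
\end{lemma}

\begin{proof}
By (H1), $\nn{GY}\le M^{0.15}$. So $G_\sigma=(H+\sigma Y)^{-1}$ exists for $0\le\sigma\le1$, and $\nn{G_\sigma\one_\cF}\le2M^{-3/4}$. The identity $G_\sigma-G=-\sigma G_\sigma YG$ gives the first claim. With (H2), it also gives $\|1/G_\sigma(m,m)\|\le2M$, and the same at $m'$.

By \eqref{eqFactor}, $\partial_\sigma G_\sigma(m,m')=-G_\sigma(m,m')\,\Xi_\sigma$, where
\[
\Xi_\sigma=\sum_{m<k<m'}Y(k)G_\sigma(k,k)+\sum_{k<m}Y(k)\frac{G_\sigma(k,m)^2}{G_\sigma(m,m)}+\sum_{k>m'}Y(k)\frac{G_\sigma(k,m')^2}{G_\sigma(m',m')} .
\]
Thus $\|\Xi_\sigma\|\le CQM^{0.15}+CM^{0.4}\le1$. Integrating in $\sigma$ completes the proof.
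\end{proof}

\subsection{A well with a prescribed zero mode}

\begin{lemma}\label{lemWell}
Let $V$ be adapted to a nonterminal node $w$ of level $n\ge0$, and let $H=\cH_V-E_w$. Let $s'$ be a passage of a child $a$ of $w$. There are a diagonal operator $W$, supported on the control sites of $w$ within $4D'$ of $s'$, and a sequence $\psi$, with the following properties.
\begin{enumerate}
\item $(H+W)\psi=0$ and $\sum_k\|\psi(k)\|e^{\gamma_n|k-s'|}\le e^{CD'}$.
\item If $n\ge1$, then $\|W(k)\|\le M^{0.95}$. If $n=0$, then $V_0+W(k)$ has norm at most $2e^\gamma+C\delta^2$, and its value lies in $[2-C\delta^2,\,2\cosh\gamma+C\delta^2]$.
\item On the control sites of $s'$ we have $\||\psi(k)|-1\|\le\epsilon_{n+1}$ and $\sum_k\chi_a(k)|\psi(k)|=1$.
\item If $m$ is a control site of $w$ with $|m-s'|\le5D'$, then $\|\log|\psi(m)|\|\le CD'$.
\item $N=\langle\psi,\psi\rangle$ satisfies $1/2\le N(x)\le Q'/2$ and $[N]'\le N(x)/8$.
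\end{enumerate}
The objects $W$, $|\psi|$ and $N$ are given by formulas that are smooth in the phase and commute with the shift $x\mapsto x+\alpha$.
\end{lemma}

\begin{proof}
\emph{Step 1: The profile.}
Let $s_j$ be the passages of $w$. Define
\begin{gather*}
\theta_j^+=\Theta\Bigl(\frac{s_j-s'}{D'}-2\Bigr)^{2d},\qquad
\theta_j^-=\Theta\Bigl(\frac{s'-s_{j+1}}{D'}-2\Bigr)^{2d},\qquad
F_j^\pm=(1+\Gamma_j^\pm)^{\theta_j^\pm}-1,\\
\sigma_j=\sum_{i<j}F_i^++\sum_{i\ge j}F_i^-,\qquad u_j=e^{-\sigma_j}.
\end{gather*}
Both sums are finite. We have $u_j=1$ for $|s_j-s'|\le2D'$, and $u_{j+1}/u_j=e^{F_j^--F_j^+}$. Far to the right $u_j$ is proportional to $\Phi_j^+$, and far to the left it is proportional to $\Phi_j^-$.

Omitting indices, we claim that
\begin{equation}\label{eqF}
0\le F(x)\le\Gamma(x),\qquad[F]\le CD,\qquad[F]'\le\frac C{r'}\Bigl(F(x)+\frac Q{Q'}\Bigr).
\end{equation}
The first bound is clear. Write $F=e^{\theta\Lambda}-1$ with $\Lambda=\log(1+\Gamma)$. By \eqref{eqGamma}, we have $\Lambda(x)\ge c$, $\|\Lambda\|\le C\delta_n^2r$ and $[\Lambda]\le C\delta_n^2$. With \eqref{eqCut} this gives $[\theta\Lambda]\le C\delta_n^2$, and hence the second bound.

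For the third bound write $\theta=\theta_0^{2d}$ and $\kappa_0=\kappa r^{-4}$, so that $[\theta_0]'\le\kappa_0$. Distinguishing $\theta_0(x)\ge\sqrt{\kappa_0}$ from $\theta_0(x)<\sqrt{\kappa_0}$, we obtain
\[
[\theta]'\le(\theta_0(x)+\kappa_0)^{2d}-\theta_0(x)^{2d}\le C\sqrt{\kappa_0}\,\bigl(\theta(x)+\kappa_0^d\bigr).
\]
Lemma~\ref{lemScales} gives $\sqrt{\kappa_0}\|\Lambda\|\le C/r'$, $[\Lambda]'\le C/r'$ and $\kappa_0^d\le Q/Q'$. Therefore $[\theta\Lambda]'\le(C/r')(\theta(x)+Q/Q')$. Finally, $[F]'\le2(1+F(x))[\theta\Lambda]'$ and $\theta(x)(1+F(x))\le CF(x)$. This proves \eqref{eqF}.

Let $\cJ=\{j:|s_j-s'|\le6D'\}$. It has at most $CD'/Q\le Q'/Q$ elements. For $j\in\cJ$, \eqref{eqF} gives
\begin{equation}\label{eqSigma}
\|\sigma_j\|\le CD',\qquad[\sigma_j]'\le C(\sigma_j(x)+1)/r' .
\end{equation}
If $\sigma_j(x)\le3\log Q'$, the second bound is at most $C\delta^2$. Otherwise it is at most $\sigma_j(x)/2$. In either case,
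\begin{equation}\label{eqU}
\|u_j\|'\le2,\qquad[u_j^2]'\le C\delta^2u_j(x)^2+(Q')^{-3},\qquad j\in\cJ .
\end{equation}

\smallskip
\noindent\emph{Step 2: The source.}
Define $A_j^\pm$ by requiring $u_i=A_j^+\Phi_i^++A_j^-\Phi_i^-$ for $i=j$ and $i=j+1$. The pairs $A^\pm_{j-1}$ and $A^\pm_j$ both represent $u_j$. Hence there is $h_j$ with
\[
A_j^+-A_{j-1}^+=h_j\Phi_j^-,\qquad A_j^--A_{j-1}^-=-h_j\Phi_j^+ .
\]
We have $A_j^-=0$ when $s_j>s'+3D'$, and $A_j^+=0$ when $s_{j+1}<s'-3D'$. So $h_j=0$ outside $\cJ_0=\{j:|s_j-s'|\le3D'+Q\}$. Put
\[
\psi^0=\sum_jh_jG\rho_j .
\]
For $k$ belonging to $s_j$, telescoping gives
\begin{equation}\label{eqPsi}
\psi^0(k)=A_{j-1}^+\phi_+(k)+A_j^-\phi_-(k)+h_j(G\rho_j)(k).
\end{equation}
Solving the linear systems, we find
\[
A_j^-\Phi_j^-=u_jp_j^+,\qquad A_{j-1}^+\Phi_j^+=u_jp_j^-,\qquad h_j\Phi_j^+\Phi_j^-=u_j(1-p_j^+-p_j^-),
\]
where
\begin{equation}\label{eqP}
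p_j^+=\frac{u_{j+1}/u_j-e^{-\Gamma_j^+}}{e^{\Gamma_j^-}-e^{-\Gamma_j^+}},\qquad
p_j^-=\frac{u_{j-1}/u_j-e^{-\Gamma_{j-1}^-}}{e^{\Gamma_{j-1}^+}-e^{-\Gamma_{j-1}^-}} .
\end{equation}
If $n=0$, then \eqref{eqPsi} says exactly that $\psi^0(j)=u_j$. If $n\ge1$, then $\|e^{-\Gamma_j^\pm}\|\le e^{-cQ}$ by \eqref{eqGamma}, and $\|p_j^\pm\|\le e^{CD}$ by \eqref{eqF}. Substituting \eqref{eqWeyl} into \eqref{eqPsi} then yields
\begin{equation}\label{eqPsi2}
\psi^0(k)=u_j\psi_j(k)\bigl(1+O(M^{1/5})\bigr).
\end{equation}

\smallskip
\noindent\emph{Step 3: The potential.}
For $k$ belonging to $s_j$, put $W(k)=-h_j\rho_j(k)/\psi^0(k)$, and put $W=0$ elsewhere. Since $H\psi^0=\sum_jh_j\rho_j$, we have $(H+W)\psi^0=0$. Let $\psi=\psi^0/Z$, where $Z=\sum_k\chi_a(k)|\psi^0(k)|$ is summed over the control sites of $s'$.

These sites belong to passages with $u_j=1$. So $Z=1$ if $n=0$. If $n\ge1$, then $Z=1+O(M^{1/5})$ by \eqref{eqPsi2}, (H2) and the definition of $\chi_a$. This gives (3). Part (4) follows from \eqref{eqSigma} and \eqref{eqPsi2}. Part (1) follows from $\|h_j\|\le e^{CD'}$ and $\nn G\le e^{D'}$.

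For $n\ge1$ we have $\|W(k)\|\le CM\|1-p_j^+-p_j^-\|\le M^{0.95}$. For $n=0$ we have $V_0+W(j)=e^{f_j}+e^{-f_{j-1}}$ with $f_j=F_j^--F_j^+$. Here $|f_j(x)|\le\gamma$, $[f_j]\le C\delta^2$ and $|f_j(x)-f_{j-1}(x)|\le C/D_1\le C\delta^2$. This proves (2).

Changing the normalization of $\phi_\pm$ changes at most the sign of $\psi$ and does not change $W$. The last assertion of the lemma follows.

\smallskip
\noindent\emph{Step 4: The mass.}
Let $n\ge1$. By \eqref{eqP}, \eqref{eqU} and \eqref{eqWeyl}, $h_j/M=u_j+O'(M^{1/4})$ for $j\in\cJ_0$. By (H1), $\|\langle G\rho_i,G\rho_j\rangle\|\le e^{-c|i-j|Q}$ for $i\ne j$. Since $\|N_j\|\le2Q$, it follows that
\[
\langle\psi^0,\psi^0\rangle=S+O'(M^{1/5}D'/Q),\qquad S=\sum_{j\in\cJ_0}u_j^2N_j .
\]
We have $1/2\le N_j(x)\le Q$ by \eqref{eqWeyl} and (H4). Hence $cD'/Q\le S(x)\le CD'$. By \eqref{eqU} and (H4),
\[
[S]'\le\sum_{j\in\cJ_0}\bigl([u_j^2]'\|N_j\|+u_j(x)^2\kappa[N_j]\bigr)\le C\delta^2S(x).
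\]
Dividing by $Z^2$ gives (5).

For $n=0$, the sequence $u_j$ decays exactly geometrically outside $\cJ_0$. So $N=\sum_{j\in\cJ_0}u_j^2N_j$ with constants $1\le N_j\le C$, and the same estimates apply.
\end{proof}

\section{The inductive step}

Let $V_n$ be adapted to every nonterminal node of level $n\ge0$. For each node $b$ of level $n+1$, let $U_b$ be a smooth function with
\begin{equation}\label{eqUb}
\supp U_b\subset\supp\chi_b,\qquad\|U_b\|'\le(M')^{0.9}.
\end{equation}
A \emph{well} $q$ is a passage $s_q$ of such a node $b$. Let $i_b$ be the last letter of $b$. Lemma~\ref{lemWell}, applied to $V_n$ and the parent of $b$, provides $W_q$, $\psi_q$ and $N_q$. On the control sites of $s_q$ put
\[
B_q(k)=\bigl(M'+i_b\eta'N_q\bigr)\frac{\chi_b(k)}{|\psi_q(k)|}+U_b(x+k\alpha),
\]
and put $B_q=0$ elsewhere. The term $M'$ is the lift, and the term $i_b\eta'N_q$ moves the eigenvalue of the well to $E_b$.

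The operators $Y_q=W_q+B_q$ have disjoint supports. The sums $\sum_qW_q$ and $\sum_qB_q$ are sampled along the orbit from smooth functions $W^{(n)}$ and $B^{(n)}$ on $\T^d$. Define
\[
V_{n+1}=V_n+W^{(n)}+B^{(n)} .
\]

\begin{proposition}\label{propStep}
The following conclusions hold.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item $V_{n+1}-V_n$ is supported in the union of the sets $\supp\chi_w$, where $w$ runs over the nonterminal nodes of level $n$. We have $\|B^{(n)}\|'\le(M')^{0.6}$, and $\|W^{(n)}\|\le M^{0.95}$ if $n\ge1$.
\item $V_{n+1}-U_a$ is adapted to $a$, for every node $a$ of level $n+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Conclusion (C1) follows from Lemma~\ref{lemWell}, and so does (H0) at level $n+1$. The objects $W_q,\psi_q,N_q$ do not depend on the functions $U_b$. So in proving (C2) we may assume $U_a=0$.

Write $a=wi$, $H=\cH_{V_n}-E_w$ and $G=H^{-1}$. We must study the inverse $G'$ of $H-i\eta'+\sum_qY_q$. Call a well \emph{resonant} if its node is a child of $w$. We first estimate
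\[
G_\varnothing=(H-i\eta')^{-1},\qquad G_q=(H-i\eta'+Y_q)^{-1}
\]
in the norm $\nn{\cdot}^\circ=\nn{\cdot}_{\gamma_n,t'}$. For matrices, $O'$ refers to this norm. Note that $B_q-i\eta'=O'(e^{CD'}\eta')$.

\smallskip
\noindent\emph{Step 1: One nonresonant well.}
A nonresonant well occurs only for $n\ge1$, and Lemma~\ref{lemStable} applies to $Y=W_q$. We then add $B_q-i\eta'$ by a Neumann series. The operator $G_\varnothing$ is obtained from $G$ in the same way. In both cases
\begin{equation}\label{eqNonres}
\nn{G_q}^\circ\le e^{CD'},\qquad G_q(m,m')=G(m,m')e^\Xi+O'\bigl((M')^{0.6}\bigr),\qquad\|\Xi\|\le1,
\end{equation}
for control sites $m\le m'\le m+2Q$ of $w$.

\smallskip
\noindent\emph{Step 2: One resonant well.}
Let $q$ be a passage of a child $b$ of $w$, and write $\psi=\psi_q$ and $N=N_q$. Choose a control site $p$ of $s_q$, with coordinate vector $\mathbf e_p$. Put $X=W_q+\mathbf e_p\otimes\mathbf e_p$ and $H_1=H+X$.

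Let $\psi^\pm$ be the solutions of $H_1\psi^\pm=0$ that agree with $\psi$ on $\{\pm(k-p)\ge0\}$. They decay at $\pm\infty$, and their Wronskian is $\psi(p)^2\neq0$. So $H_1$ has trivial kernel. As a finite rank perturbation of $H$, it is invertible, and
\[
G_1(k,l)=H_1^{-1}(k,l)=\psi^-(k)\psi^+(l)/\psi(p)^2,\qquad k\le l .
\]
The diagonal entries of $H_1$ have norm at most $C$. Hence $\|\psi^\pm(k)\|'\le e^{CD'}$ for $|k-s_q|\le4D'$. The identity $G_1=G-GXG+GXG_1XG$ now gives $\nn{G_1}^\circ\le e^{CD'}$. Also $G_1\mathbf e_p=\psi/\psi(p)$.

Let $B=B_q-i\eta'$. Then $G_B=(H_1+B)^{-1}=G_1-G_1BG_1+O'(e^{CD'}(\eta')^2)$. Put
\[
g=\psi(p)G_B\mathbf e_p,\qquad f_q=\psi(p)^2\bigl(1-G_B(p,p)\bigr).
\]
Then
\[
f_q=\langle\psi,B\psi\rangle+O'\bigl(e^{CD'}(\eta')^2\bigr),\qquad
\langle\psi,B\psi\rangle=M'+(i_b-i)\eta'N+\langle\psi,U_b\psi\rangle,
\]
where the last term involves only the control sites of $s_q$. Since $\eta'=(M')^{2/3}$, Lemma~\ref{lemWell}(5) and \eqref{eqUb} give
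\begin{equation}\label{eqf}
f_q=\begin{cases}M'\bigl(1+O'((M')^{0.3})\bigr),&b=a,\\[1mm](i_b-i)\eta'N\bigl(1+O'((M')^{0.2})\bigr),&b\ne a.\end{cases}
\end{equation}
In particular $f_q$ is invertible and $[\log|f_q|]'\le1$. The rank one formula gives $G_q=G_B+g\otimes g/f_q$, and hence
\begin{equation}\label{eqRes}
f_qG_q=\psi\otimes\psi+O'\bigl((M')^{0.6}\bigr).
\end{equation}
Combining this with Step 1, we obtain
\begin{equation}\label{eqLocal}
\nn{G_q}^\circ\le e^{CD'}/M'\ \text{ for the wells of }a,\qquad\nn{G_q}^\circ\le e^{CD'}/\eta'\ \text{ in all other cases}.
\end{equation}

\smallskip
\noindent\emph{Step 3: Gluing.}
Let $\mathcal Q$ be the set of all wells, or of all wells but one, and put $H_{\mathcal Q}=H-i\eta'+\sum_{q\in\mathcal Q}Y_q$. For $l\in\Z$, let $q(l)$ be the well of $\mathcal Q$ within $\Delta'/3$ of $l$. If there is none, let $q(l)=\varnothing$. Define $\widetilde G(k,l)=G_{q(l)}(k,l)$. Then
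\[
H_{\mathcal Q}\widetilde G=1+R,\qquad R(k,l)=\sum_{q\in\mathcal Q,\ q\ne q(l)}Y_q(k)\widetilde G(k,l),
\]
and $R(k,l)=0$ unless $|k-l|\ge\Delta'/4$. Our parameters satisfy $\gamma_n-\gamma_{n+1}\ge e^{-D'}$ and $(\gamma_n-\gamma_{n+1})\Delta'/4=5\log(1/M')$. So \eqref{eqLocal} gives $\nn{\widetilde G}'\le e^{CD'}/M'$ and $\nn R'\le e^{CD'}(M')^4$. Therefore $H_{\mathcal Q}$ is invertible and
\begin{equation}\label{eqGlue}
\nn{H_{\mathcal Q}^{-1}-\widetilde G}'\le(M')^2 .
\end{equation}

Take all wells. If $l$ is a control site of a node other than $a$, then $q(l)$ is a well of that node. So \eqref{eqLocal} and \eqref{eqGlue} give (H1).

Let $q$ be a well of $a$. By \eqref{eqf}--\eqref{eqGlue} and Lemma~\ref{lemWell}(3), (H2) holds with the germs $\psi_q(k)$. Put $\rho=\chi_a\sgn\psi_q$ on the control sites of $s_q$. Since $\langle\psi_q,\rho\rangle=1$, the same estimates give $\sum_k\|M'(G'\rho)(k)-\psi_q(k)\|'\le e^{CD'}(M')^{0.3}$. Hence $(M')^2\langle G'\rho,G'\rho\rangle=N_q+O'((M')^{1/4})$, and (H4) follows from Lemma~\ref{lemWell}(5).

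\smallskip
\noindent\emph{Step 4: Oscillation between consecutive passages.}
It remains to prove (H3). Let $q,q^*$ be consecutive resonant wells, with control sites $p<p^*$. Choose a control site $m$ of $w$ within $Q$ of $(s_q+s_{q^*})/2$. Choose control sites $m_0<\dots<m_h=m$ in consecutive passages of $w$, with $4D'<m_0-s_q\le5D'$.

Let $G''$ be the Green function with the well $q$ deleted. On $[m_0,\infty)$, the sequences $G'(p,\cdot)$ and $G''(m_0,\cdot)$ are decaying solutions of the same equation, so they are proportional. By \eqref{eqFactor},
\begin{equation}\label{eqChain}
G'(p,m)=G'(p,m_0)\prod_{j<h}\frac{G''(m_j,m_{j+1})}{G''(m_j,m_j)},
\end{equation}
provided the denominators are invertible, which we check next.

Each $m_j$ is farther than $\Delta'/3$ from all resonant wells other than $q$, and $m$ is also that far from $q$. So \eqref{eqGlue} and \eqref{eqNonres} apply to every entry of $G''$ in \eqref{eqChain}, and to $G'(m,m)$. By \eqref{eqGamma}, each of these entries is invertible, and the logarithm of its modulus has the form $O(Q)+O'((M')^{1/2})$. By Lemma~\ref{lemCalc}(2), this logarithm has oscillation $[\cdot]'$ at most $C\kappa Q+C(M')^{1/2}$.

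Next, \eqref{eqRes}, \eqref{eqGlue} and Lemma~\ref{lemWell}(4) give
\[
\log|G'(p,m_0)|=\log|\psi_q(p)|+\log|\psi_q(m_0)|-\log|f_q|+O'\bigl((M')^{1/2}\bigr).
\]
Its oscillation $[\cdot]'$ is at most $C\kappa D'+C$. In the same way, $[\log|G'(p,p)|]'\le C$.

Since $h\le CQ'/Q$, we obtain $[\log|G'(p,m)|]'\le C\kappa Q'+C$. The mirror image argument treats $G'(m,p^*)$. By \eqref{eqFactor} and Lemma~\ref{lemScales},
\[
[\log|G'(p,p^*)|]'\le C\kappa Q'+C\le C\delta^2D' .
\]
Exactly two resonant wells lie between consecutive passages of $a$. Two more applications of \eqref{eqFactor} give (H3).
\end{proof}

\section{Initialization and convergence}

We begin with $V_0=2\cosh\gamma$ and iterate Proposition~\ref{propStep}. We set $U_b=0$ unless $b$ is a terminal node of level at least $n_0$. Let $\mathcal T$ be the set of these terminal nodes.

\begin{theorem}\label{thmLimit}
The functions $U_b$, $b\in\mathcal T$, can be chosen so that $V_n$ converges uniformly to a potential $V$ with the following properties.
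\begin{enumerate}
\item $V\in G^{\mathfrak s}$ for every $\mathfrak s>1+1/d$, and $2-C\delta\le V\le2\cosh\gamma+C\delta$.
\item Each $V_n$ is adapted to every nonterminal node of level $n$.
\item For every $b\in\mathcal T$ and every phase $x$, the equation $\cH_V(x)u=E_bu$ has a bounded nonzero solution $u_x$. Up to sign, $u_x$ is locally smooth in $x$ and $u_{x+\alpha}(k)=u_x(k+1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Convergence.}
For $b\in\mathcal T$ of level $n$, let $\mathcal K_b$ be the set of smooth $U$ with $\supp U\subset\supp\chi_b$ and $\|U\|_{t_n}\le M_n^{0.9}$. It is convex and contains $0$. It is compact in $C^0(\T^d)$ by the Arzel\`a--Ascoli theorem and Fatou's lemma. Put $\mathcal K=\prod_{b\in\mathcal T}\mathcal K_b$.

For any $\mathbf U=(U_b)\in\mathcal K$, Proposition~\ref{propStep} produces potentials $V_n$ satisfying (2). By (C1), Lemma~\ref{lemScales} and $M_{n+1}\le M_n^2$, they converge to a limit $V$ with
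\begin{equation}\label{eqTail}
\|V-V_n\|_1\le\sum_{m\ge n}\bigl(e^{CD_m}M_m^{0.95}+e^{CD_{m+1}}M_{m+1}^{0.6}\bigr)\le M_n^{0.9},\qquad n\ge n_0 .
\end{equation}
The norm $\|V_{n_0}\|_1$ is bounded by (H0) and Lemma~\ref{lemCalc}(2). So Lemma~\ref{lemCalc}(3) gives the regularity in (1). The bounds in (1) follow from Lemma~\ref{lemWell}(2), since $|V-V_0-W^{(0)}|\le\delta$.

\smallskip
\noindent\emph{The cancellation map.}
Fix $b\in\mathcal T$, of level $n$. By (C2), $V_n-U_b$ is adapted to $b$. Let $H$, $G$, $\phi_\pm$ and $\psi_j$ be the associated objects.

The supports of the weights are nested, so $Y=V-V_n$ is supported on the control sites of the nonterminal nodes of level $n$. By \eqref{eqTail}, Lemma~\ref{lemStable} applies to $H+Y=\cH_{V-U_b}-E_b$. Put
\[
\rho(k)=\chi_b(k)\sgn\phi_+(k)\quad(k\in\Z),\qquad u=G_Y\rho .
\]
The sequence $u$ is bounded. Since $\phi_+$ does not vanish at control sites, $\rho$ and $u$ are smooth in the phase wherever $\phi_+$ is smoothly normalized. They are independent of that normalization up to a common sign.

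If $k$ belongs to the passage $s_j$ of $b$, then
\[
Mu(k)=\psi_j(k)+O(M^{1/4}).
\]
Indeed, $\rho_j$ contributes the main term by \eqref{eqWeyl}. The other passages contribute $O(e^{-cQ})$ by (H1). Replacing $G$ by $G_Y$ costs $O(M^{0.4})$.

Therefore the formula
\[
\widehat U_b(x+k\alpha)=-\rho(k)/u(k)\quad\text{at the control sites of }b,
\]
extended by zero, defines a smooth function on $\T^d$. It satisfies $\|\widehat U_b\|_{t_n}\le CM_n$, so $\widehat U_b\in\mathcal K_b$. We have thus defined a map $\mathbf U\mapsto\widehat{\mathbf U}$ from $\mathcal K$ to itself.

\smallskip
\noindent\emph{The fixed point.}
This map is continuous for the product of the uniform topologies. To see this, note that the values of $V_{n+1}$ are computed from the values of the Green functions of $V_n$ and of finitely many $U_b$. These Green functions decay uniformly, and the denominators and signs involved come from nonvanishing quantities. So each $V_n$ depends continuously on $\mathbf U$. By \eqref{eqTail}, so does $V$, and hence so does each $\widehat U_b$.

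The Schauder--Tychonoff theorem gives a fixed point. There,
\[
(\cH_V-E_b)u=(H+Y)u+U_bu=\rho+\widehat U_bu=0,
\]
which proves (3).
\end{proof}

\section{Lyapunov exponent bounds and proof of Theorem~\ref{thmMain}}

Write $L(V,E)$ for the Lyapunov exponent of $\cH_V$, which equals that of $H_{\alpha,V,x}$. Let $V$ be the potential of Theorem~\ref{thmLimit}, and set
\[
\mathcal C_0=\Bigl\{\sum_{n\ge1}i_n\eta_n:\ i_n\in\{0,1\}\Bigr\}.
\]
Since $\eta_{n+1}<\eta_n/10$, this is a Cantor set.

\subsection{Lower bound on the Cantor set}

\begin{proposition}\label{propLower}
For every $E\in\mathcal C_0$ we have $L(V,E)\ge\gamma-31\delta$.
\end{proposition}

\begin{proof}
Let $E=\sum i_n\eta_n$ and $a_n=i_1\dots i_n$. Then $V_n$ is adapted to $a_n$. At every phase, a column of the Green function at a control site is a nonzero solution on a right half-line. By (H1) it is $O(e^{-\gamma_nk})$. The transfer matrices have determinant one, so $L(V_n,E_{a_n})\ge\gamma_n\ge\gamma-31\delta$.

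By \eqref{eqLE}, $L$ is upper semicontinuous on $C^0(\T^d)\times\R$. Since $(V_n,E_{a_n})\to(V,E)$, the bound passes to the limit.
\end{proof}

\subsection{Vanishing at the terminal energies}

\begin{proposition}\label{propZero}
For every $b\in\mathcal T$ we have $L(V,E_b)=0$.
\end{proposition}

\begin{proof}
Suppose the exponent is positive. By Oseledets' theorem, for almost every phase each nonzero solution grows exponentially in at least one direction. This contradicts Theorem~\ref{thmLimit}(3).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Choose $0<\gamma<\arccosh(1+\lambda)$ within $\varepsilon/2$ of $\arccosh(1+\lambda)$. Take $\delta$ small enough for the construction and with $31\delta\le\varepsilon/2$. Put
\[
v=\frac{V-1-\cosh\gamma}\lambda,\qquad\mathcal C=\mathcal C_0-1-\cosh\gamma .
\]
By Theorem~\ref{thmLimit}(1), $v$ has the stated regularity, and $\|v\|_{C^0}\le(\cosh\gamma-1+C\delta)/\lambda\le1$ for small $\delta$. Proposition~\ref{propLower} gives the lower bound on $\mathcal C$.

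For $E=\sum i_n\eta_n\in\mathcal C_0$, let $b_n=i_1\dots i_{n-1}2$. Then $\eta_n/2\le E_{b_n}-E\le2\eta_n$, so $E_{b_n}$ decreases strictly to $E$. By Proposition~\ref{propZero}, the exponent vanishes at $E_{b_n}$ for all $n\ge n_0$. Energies with zero exponent lie in the spectrum, which is closed. Hence $\mathcal C\subset\Sigma$.
\end{proof}

The next lemma proves \eqref{eqApriori}.

\begin{lemma}\label{lemUpper}
If $\|v\|_{C^0}\le1$ and $E\in\Sigma$, then $L_v(E)\le\arccosh(1+\lambda)$.
\end{lemma}

\begin{proof}
Since $|E|\le2+\lambda$, we can write $E-\lambda v(x+m\alpha)=E_0+\beta_m$ with $|E_0|\le2$ and $|\beta_m|\le2\lambda$. Let $y$ solve $y_{m+1}+y_{m-1}=(E_0+\beta_m)y_m$ with $y_0=0$ and $y_1=1$. Let $y^0$ be the corresponding solution for $\beta=0$. Then $|y^0_m|\le m$ and
\[
y_m=y_m^0+\sum_{0<k<m}y^0_{m-k}\beta_ky_k .
\]
By induction, $|y_m|$ is at most the solution for $E_0=2$ and $\beta\equiv2\lambda$. That solution grows at the rate $\arccosh(1+\lambda)$. Up to sign, the entries of the transfer matrices are values of such solutions.
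\end{proof}

\subsection{Absolutely continuous spectrum}

Let $\alpha$ be Diophantine with exponent $\tau$, which we may take larger than $d$. Call $\varrho\in\R$ \emph{Diophantine with respect to} $\alpha$ if $\inf_{\bk\in\Z^d}(1+|\bk|)^\tau\|2\varrho-\bk\cdot\alpha\|_\T>0$. Almost every $\varrho$ has this property. For fibered rotation numbers, it is invariant under conjugacy of cocycles.

We use the following theorem of Cai and Ge \cite[Theorem~1.3]{CG}. \emph{For each $A_0\in\mathrm{SL}(2,\R)$ there are $p\in\mathbb N$ and $\varepsilon_0>0$ with the following property. Suppose that $f\in C^p(\T^d,\mathrm{sl}(2,\R))$, that $\|f\|_{C^p}\le\varepsilon_0$, and that the fibered rotation number of $(\alpha,A_0e^f)$ is Diophantine with respect to $\alpha$. Then this cocycle is conjugate to a constant by a continuous map $\R^d/2\Z^d\to\mathrm{SL}(2,\R)$.}

\begin{proof}[Proof of Corollary~\ref{corAC}]
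Fix $b\in\mathcal T$ and put $E^*=E_b-1-\cosh\gamma$. By Theorem~\ref{thmLimit}(3), the vectors $\pm(u_x(0),-u_x(-1))^{\mathsf T}$ lift to a smooth nonvanishing map $\xi\colon\R^d\to\R^2$. It is $\Z^d$-periodic up to sign, and $A_{v,E^*}(x)\xi(x)=\pm\xi(x+\alpha)$ with a constant sign.

In the frame $(\xi,\xi^\perp/|\xi|^2)$ the cocycle becomes $\pm\left(\begin{smallmatrix}1&g(x)\\0&1\end{smallmatrix}\right)$ with $g\in C^\infty(\T^d)$. Since $\alpha$ is Diophantine, $g$ is smoothly cohomologous to a constant. So $A_{v,E^*}$ is smoothly conjugate to a constant $A_0$. The same conjugacy takes $A_{v,E}$ to $A_0e^{f_E}$, where $f_E\to0$ in $C^\infty(\T^d)$ as $E\to E^*$.

Let $I$ be a sufficiently small open interval around $E^*$. Let $\mathcal B\subset I$ be the set of energies whose rotation number $\varrho(E)$ is Diophantine with respect to $\alpha$. For $E\in\mathcal B$ the cocycle is conjugate to a constant, which is elliptic because $2\varrho(E)\notin\Z^d\cdot\alpha+\Z$. So all solutions are bounded for all phases, and $L_v=0$ on $\mathcal B$.

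The integrated density of states equals $1-2\varrho$. It is continuous, and it is not constant on $I$ because $E^*\in\Sigma$. Hence $\mathcal B$ has positive density of states measure. On a set of energies where all solutions are bounded, the spectral measures are absolutely continuous \cite{Si}. The density of states measure is an average of spectral measures, so $\mathcal B$ has positive Lebesgue measure.

The energies $E^*$ accumulate at every point of $\mathcal C$, which proves the first assertion. The second follows from the Ishii--Pastur--Kotani theorem \cite{DF}, which identifies the almost sure absolutely continuous spectrum with the essential closure of $\{L_v=0\}$.
\end{proof}

\end{document}
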